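\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}

\title[All limit flows of zeros]{All limit flows of the zeros of polynomials under iterated differentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the zeros of polynomials $Q_n$, $\deg Q_n=n$, are uniformly bounded and have a limit distribution $\mu_0$ in the complex plane. Mart\'{\i}nez-Finkelshtein and Rakhmanov asked which limit distributions $\mu_t$ are then possible for the zeros of $Q_n^{(k)}$ as $k/n\to t$. For every $\mu_0$ we determine all the flows $(\mu_t)_{0<t<1}$ that occur. Each way of including the logarithmic potential of $\mu_0$ in an ultrametric family of subharmonic functions yields a flow, through a min--max formula over networks of contours, and there are no other flows. The main tool is a $\dbar$-estimate with ultrametric weights.

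We deduce a necessary and sufficient condition for $\mu_0$ to determine its flow. For rotationally invariant $\mu_0$ we list all possible $\mu_t$ explicitly. For measures on arcs we show that uniqueness fails as soon as an entropy inequality is violated at one point. This happens for the equilibrium measure of a half-circle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $Q_n$, $n\in\N$, be monic polynomials with $\deg Q_n=n$, and let $\sigma_{n,k}$ be the measure that puts mass $1/n$ at each zero of $Q_n^{(k)}$, counted with multiplicity. We fix a probability measure $\mu_0$ with compact support in $\C$, and call $\{Q_n\}$ \emph{admissible} if its zeros are uniformly bounded and $\sigma_{n,0}\to\mu_0$ weakly.

Mart\'{\i}nez-Finkelshtein and Rakhmanov \cite{MFR} asked which measures can be limits of $\sigma_{n,k}$ as $k/n\to t$. They proved that outside the convex hull of $\supp\mu_0$ the Cauchy transform $\mathcal C(z,t)$ of any limit is determined by the Hopf equation
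\begin{equation}\label{hopf}
\partial_t\mathcal C=\frac{\partial_z\mathcal C}{\mathcal C}.
\end{equation}
This settles the question for real zeros. For complex zeros it leaves open what happens inside the hull, and there the answer can depend on the sequence. For instance, $z^n-1$ and the Kac polynomials have the same limit distribution of zeros, while their high derivatives do not.

We say that $(\mu_t)_{0<t<1}$ is the \emph{flow} of an admissible sequence, or of a subsequence, if for all $t$ outside a countable set we have $\sigma_{n,k_n}\to\mu_t$ whenever $k_n/n\to t$. Flows that agree outside a countable set are identified. Our aim is to find all flows, for an arbitrary $\mu_0$. The answer requires two definitions. Put
$$
U^\mu(z)=\int\log|z-s|\,d\mu(s),\qquad U=U^{\mu_0}.
$$
Throughout, the constant $-\infty$ counts as a subharmonic function. Let $\mathcal S$ be the class of subharmonic functions on $\C$ that are bounded above by $\log^+|s|$ plus a constant.

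Let $E$ be a vector space over $\Q$ of finite or countable dimension. A family $u=(u_v)_{v\in E}$ of subharmonic functions is \emph{ultrametric} if
\begin{equation}\label{ultra}
u_0\equiv-\infty,\qquad u_{qv}=u_v\quad(q\in\Q\setminus\{0\}),\qquad u_{v+v'}\le\max(u_v,u_{v'}).
\end{equation}
A \emph{lift} of $\mu_0$ is an ultrametric family in $\mathcal S$ with a marked vector $v_0\in E$ such that $u_{v_0}=U$.

A \emph{network} around $z\in\C$ is a finite collection of piecewise smooth oriented paths $\gamma_j\subset\C\setminus\{z\}$ with labels $v_j\in E$ that obeys Kirchhoff's law: at every point, the labels of the paths that end there and the labels of the paths that start there have the same sum. Its \emph{period} is
$$
\sum_j v_j\,\frac1{2\pi i}\int_{\gamma_j}\frac{ds}{s-z}.
$$
In a basis of $E$, each coordinate of a network is a rational combination of closed curves, so the period belongs to $E$. For a lift $u$ and $0<t<1$ we define
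\begin{equation}\label{Phiu}
\Phi_u(z,t)=\inf\ \max_j\ \max_{s\in\gamma_j}\bigl(u_{v_j}(s)-t\log|s-z|\bigr),
\end{equation}
where the infimum is over all networks around $z$ with period $v_0$.

\begin{thm}\label{thm:intro}
Let $\mu_0$ be any compactly supported probability measure on $\C$. Every admissible sequence has a subsequence with a flow, and every such flow has the form
\begin{equation}\label{flow}
\mu_t=\frac1{2\pi}\Delta_z\Phi_u(z,t)
\end{equation}
for some lift $u$ of $\mu_0$. Conversely, for every lift $u$ of $\mu_0$, formula \eqref{flow} is the flow of an admissible sequence defined for all $n$.
\end{thm}

One should think of $u_v$ as the growth rate of an auxiliary polynomial that depends linearly on $v$ and equals $Q_n$ for $v=v_0$. The inequality in \eqref{ultra} leaves room for cancellation. A network is a way of breaking Cauchy's integral for $Q_n^{(k)}(z)$ into pieces and moving the contour of each piece separately. The first half of the theorem says that this accounts for all the exponential cancellation in the integral. The second half, which is the hard one, says that \eqref{ultra} is the only constraint on the pieces and that the resulting bound is attained.

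Thus the information missing from $\mu_0$ is a single object of potential theory, given at time zero. No regularity is assumed of $\mu_0$. The cases of most interest here are measures that live on curves, such as the zero distributions of approximation theory. Section~\ref{sec:main} contains a uniqueness criterion and explicit results for circles and arcs.

\medskip

We now describe earlier work. For real zeros, the flow was predicted by Steinerberger \cite{St} and identified with fractional free convolution in \cite{HK}; see also \cite{MFR}. For rotationally invariant $\mu_0$, one particular flow was proposed and studied in \cite{OS,HK,HHJK}. O'Rourke \cite{OR} and, under additional hypotheses, Jalowy \cite{Ja} recently proved that polynomials with independent zeros follow it. Special deterministic configurations are treated in \cite{HP,NV}, and \cite{HP} states a universality conjecture in this setting. For independent zeros and $k=o(n)$, see \cite{ANP,Zh}.

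The derivatives of powers of a fixed polynomial were analyzed in \cite{BHS,HS} by the saddle point method. For $E=\Q$, formula \eqref{Phiu} is the bound on which that method rests. A related analogue of the Hopf--Lax formula is noted in \cite[Remark 5.4]{HHJK2}. These works identify the limit for particular classes of sequences. We know of no earlier description of all the flows that start from a given measure in the plane.

Several ideas below come from other subjects. Tuples of subharmonic functions whose maximum is attained at least twice are the basis of the approach of Eremenko and Sodin to value distribution theory \cite{ES}, and Proposition~\ref{prop:key} is a relative of their lemma on such tuples. Ultrametric norms depending on a point describe WKB limits of differential equations in \cite{KNPS}. Our networks resemble the rapid decay cycles of \cite{BE}. Correcting a smooth function to a holomorphic one by a weighted $\dbar$-estimate is H\"ormander's method \cite{Ho}, and Proposition~\ref{prop:rigid} is an overconvergence argument in the manner of Ostrowski.

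The new analytic ingredient is Proposition~\ref{prop:dbar}. It shows that an ultrametric family can serve as the weight in a $\dbar$-estimate for vector-valued functions, although no curvature condition is imposed on it. The reason is that any two flags in a vector space have a common adapted basis.

\section{Main results}\label{sec:main}

We write $\D_r=\{|z|<r\}$, $P^{[k]}=P^{(k)}/k!$ and $H(t)=-t\log t-(1-t)\log(1-t)$, and $dA$ denotes area. For functions on a metric space, $f_n\Rightarrow f$ means that for every $x$ we have $\limsup f_n(x_n)\le f(x)$ for all sequences $x_n\to x$, and $f_n(x_n)\to f(x)$ for at least one of them. The standard properties of this convergence are listed as (A1)--(A3) in Appendix~\ref{app}.

For an admissible sequence put
$$
\Phi_n(z,t)=\frac1n\log\bigl|Q_n^{[k]}(z)\bigr|=\frac1n\log\binom nk+U^{\sigma_{n,k}}(z),\qquad k=\lceil tn\rceil .
$$
If $\Phi_n\Rightarrow\Phi$ on $\C\times(0,1)$, possibly along a subsequence, we call $\Phi$ a \emph{profile}. Profiles and flows carry the same information:

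\begin{prop}\label{prop:profile}
Every admissible sequence has a subsequence with a profile $\Phi$. For each $t$ we have $\Phi(\cdot,t)=H(t)+U^{\mu_t}$, where $\mu_t$ is a compactly supported measure of mass $1-t$, and $(\mu_t)$ is the flow of this subsequence. Different profiles give different flows. Moreover, for every $t\in(0,1)$ and $k_n/n\to t$, each limit point $\nu$ of $\sigma_{n,k_n}$ along the subsequence satisfies
\begin{equation}\label{sandwich}
\limsup_{z'\to z,\ t'\downarrow t}\Phi(z',t')\le H(t)+U^\nu(z)\le\Phi(z,t).
\end{equation}
\end{prop}

Theorem~\ref{thm:intro} is therefore contained in the following statement.

\begin{thm}\label{thm:main}
Let $\mu_0$ be a compactly supported probability measure on $\C$.
\begin{enumerate}[(i)]
\item Every profile equals $\Phi_u$ for some lift $u$ of $\mu_0$.
\item For every lift $u$ of $\mu_0$ there is an admissible sequence $\{Q_n\}_{n\in\N}$ with $\Phi_n\Rightarrow\Phi_u$.
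\end{enumerate}
\end{thm}

\begin{remark}
(a) A flow that occurs along some sparse sequence of degrees also occurs along all degrees.

(b) The exceptional times in the definition of a flow cannot be avoided. For $Q_n=z^n-z^{\lfloor n/2\rfloor}$ the limit at $t=1/2$ depends on the choice of $k_n$. At such times, for general $\mu_0$, we claim only the bounds \eqref{sandwich}.

(c) Different lifts may give the same flow.
\end{remark}

The extreme values of the profiles involve only lifts of dimension one and two. For $\alpha\in\mathcal S$ let
$$
W_\alpha(z,t)=\inf_\gamma\ \max_{s\in\gamma}\bigl(\alpha(s)-t\log|s-z|\bigr),
$$
the infimum being over closed curves with nonzero winding number about $z$. We call $\alpha,\beta\in\mathcal S$ a \emph{splitting} of $U$ if at every point the largest of the three numbers $\alpha,\beta,U$ occurs at least twice.

\begin{cor}\label{cor:unique}
The function $W_U$ is the largest profile, and at every point $(z,t)$
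\begin{equation}\label{lower}
\inf_{\text{\rm profiles}}\Phi=\inf_{\text{\rm splittings}}\max(W_\alpha,W_\beta).
\end{equation}
Hence $\mu_0$ has only one flow if and only if $W_U\le\max(W_\alpha,W_\beta)$ for every splitting of $U$. Otherwise it has a continuum of flows.
\end{cor}

For rotationally invariant measures the possible limits can be listed, with no exceptional times. Let $m(r)=\mu_0(\overline{\D_r})$, and put
\begin{align*}
w_t(z)&=\inf_{r>|z|}\bigl(U(r)-t\log(r-|z|)\bigr),\\
\Gamma_t&=\bigl\{s\,(1-t/m(|s|)):\ s\ne0,\ m(|s|)>t,\ m\text{ is continuous at }|s|\bigr\}.
\end{align*}

\begin{thm}\label{thm:radial}
Let $\mu_0$ be rotationally invariant, and let $k_n/n\to t\in(0,1)$. A compactly supported measure $\nu$ of mass $1-t$ is the limit of $\sigma_{n,k_n}$ for some admissible sequence if and only if
\begin{equation}\label{radial}
H(t)+U^\nu\le w_t\quad\text{on }\C,\qquad H(t)+U^\nu=w_t\quad\text{on }\Gamma_t .
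\end{equation}
\end{thm}

The measure $\frac1{2\pi}\Delta w_t$ is the one found in \cite{OS,HK,OR,Ja}. If $\mu_0$ charges no circle $|s|=r>0$, then $\Gamma_t=\C\setminus\{0\}$, and this measure is the only limit. A charged circle with $m(r)>t$ opens into the annulus
$$
r\,(1-t/m(r-))<|z|<r\,(1-t/m(r)),
$$
or into a disk if $m(r-)\le t$. There the potential can be lowered in any way that keeps it subharmonic.

Our last result concerns arcs. Its first hypothesis holds if, near $s_0$, the measure $\mu_0$ lives on an analytic arc through $s_0$ and has a positive analytic density. In that case $p_\pm$ are the two boundary values at $s_0$ of its Cauchy transform.

\begin{thm}\label{thm:arc}
Suppose that $U=\max(\Re f_+,\Re f_-)$ near a point $s_0$, where $f_\pm$ are holomorphic and $\Re f_+(s_0)=\Re f_-(s_0)$. Put $p_\pm=f_\pm'(s_0)$. If
\begin{equation}\label{entropy}
|\lambda p_++(1-\lambda)p_-|>|p_+|^\lambda\,|p_-|^{1-\lambda}\quad\text{for some }\lambda\in(0,1),
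\end{equation}
then there are two admissible sequences whose measures $\mu_t$ differ for all sufficiently small $t>0$.
\end{thm}

Condition \eqref{entropy} says that $\log|p|$ rises above its chord on the segment $[p_-,p_+]$. In other words, the arc is a shock of \eqref{hopf} that violates the analogue of Oleinik's entropy condition \cite{Ol}. We do not prove a converse to Theorem~\ref{thm:arc}.

\section{Proof of Proposition~\ref{prop:profile} and of statement (i) of Theorem~\ref{thm:main}}\label{sec:nec}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
A subsequence with a profile exists by (A1), and we work along it. Cauchy's inequalities give
\begin{equation}\label{cauchyineq}
|Q_n^{[j]}(z)|\le r^{k-j}\max_{|s-z|\le r}|Q_n^{[k]}(s)|,\qquad j\ge k,\quad r>0 .
\end{equation}
Let $k_n/n\to t$, let $\nu$ be a limit point of $\sigma_{n,k_n}$, and put $V=H(t)+U^\nu$. By the Gauss--Lucas theorem, $\nu$ has compact support and mass $1-t$. Along a further subsequence, $\Phi_n(\cdot,k_n/n)\to V$ in $L^1_{\rm loc}$. By (A2) and \eqref{cauchyineq},
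\begin{equation}\label{twosided}
V\le\Phi(\cdot,t),\qquad \Phi(z,t')\le\max_{|s-z|\le r}V(s)-(t'-t)\log r\quad(t'>t).
\end{equation}
This implies \eqref{sandwich}.

Next we show that $V=\Phi(\cdot,t)$ for a suitable choice of $k_n$. Let $\{z_i\}$ be a test set for $\Phi(\cdot,t)$, in the sense of (A3). Choose $z_{i,n}\to z_i$ and $k_{i,n}/n\to t$ with $\Phi_n(z_{i,n},k_{i,n}/n)\to\Phi(z_i,t)$. Put $k_n=\min_{i\le i(n)}k_{i,n}$, where $i(n)\to\infty$ so slowly that $k_n/n\to t$. Then \eqref{cauchyineq}, followed by $r\to0$, gives $\Phi(z_i,t)\le V(z_i)$ for all $i$. Hence $V=\Phi(\cdot,t)$, and this defines $\mu_t$.

Let $I(t)=\int\Phi(z,t)e^{-|z|^2}dA$. For an arbitrary $V$ as above, \eqref{sandwich} and Fatou's lemma give
$$
\limsup_{t'\downarrow t}I(t')\le\int Ve^{-|z|^2}dA\le I(t).
$$
If the outer terms differ, there are rationals $q$ and $t_1>t$ with $I(t)>q$ and $I<q$ on $(t,t_1)$, and the pair $(q,t_1)$ determines $t$. So they agree for all but countably many $t$, and then $\nu=\mu_t$. Thus $(\mu_t)$ is the flow.

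Finally, \eqref{twosided} and the upper semicontinuity of $\Phi$ show that
$$
\Phi(z,t)=\lim_{r\to0}\ \limsup_{j\to\infty}\ \max_{|s-z|\le r}\Phi(s,t_j)
$$
for any sequence $t_j\uparrow t$. So the flow determines the profile.
\end{proof}

For a $\Q$-linear map $F$ from $E$ to the polynomials, we write $F_v$ for the image of $v$.

\begin{prop}\label{prop:upper}
Let $u$ be a lift. Let $F_n$ be $\Q$-linear maps into the polynomials, defined on subspaces of $E$ that eventually contain any given vector, and suppose that
\begin{equation}\label{dominated}
\limsup_n\frac1n\log|F_{n,v}(s_n)|\le u_v(s)\qquad\text{for all }v\in E,\ s_n\to s .
\end{equation}
Then $\limsup\frac1n\log|F_{n,v_0}^{[k_n]}(z_n)|\le\Phi_u(z,t)$ whenever $z_n\to z$ and $k_n/n\to t$.
\end{prop}

\begin{proof}
Take a network around $z$ with period $v_0$. For large $n$ it has the same period around $z_n$, and
$$
F^{[k]}_{n,v_0}(z_n)=\sum_j\frac1{2\pi i}\int_{\gamma_j}\frac{F_{n,v_j}(s)}{(s-z_n)^{k+1}}\,ds .
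$$
To see this, expand $F_{n,v}$ in powers of $s-z_n$. The $k$th power gives the left-hand side. Every other term has a single-valued primitive that is linear in $v$, and it cancels by Kirchhoff's law. Now apply \eqref{dominated} on the compact sets $\gamma_j$.
\end{proof}

Let $T_n^{\zeta,\tau}$ be the Taylor polynomial of $Q_n$ at $\zeta$ of order $\lfloor\tau n\rfloor$.

\begin{prop}\label{prop:taylor}
Suppose that $\Phi_n\Rightarrow\Phi$ and $\Phi(z,t)<c$. For every sufficiently large $R$ there is $\delta>0$ with the following property. If $|\zeta-z|\le\delta$, $|\tau-t|\le\delta$ and $n$ is large, then the quantity $e^{nc}|s-z|^{tn}$ bounds $|T_n^{\zeta,\tau}(s)|$ within distance $\delta$ of the circle $|s-z|=R$, and it bounds $|Q_n(s)-T_n^{\zeta,\tau}(s)|$ within distance $\delta$ of the circle $|s-z|=1/R$.
\end{prop}

\begin{proof}
Take $\Phi(z,t)<c'<c$. There are $\delta_0>0$ and $C$ such that, for $|\zeta-z|\le\delta_0$ and large $n$, the coefficients $a_j=Q_n^{[j]}(\zeta)$ satisfy $|a_j|\le e^{nc'}$ when $|j/n-t|\le\delta_0$, and $|a_j|\le e^{nC}$ for all $j$. If $R>1$ and $C-\delta_0\log R\le c'$, then
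$$
|a_j|R^{j}\le e^{nc'}R^{tn}\quad(j\le tn),\qquad |a_j|R^{-j}\le e^{nc'}R^{-tn}\quad(j\ge tn).
$$
Summation gives the two bounds on the circles themselves for $\zeta=z$ and $\tau=t$, with $(n+1)e^{nc'}$ in place of $e^{nc}$. Moving $s$, $\zeta$ and $\tau$ by at most $\delta<\delta_0$ costs a factor $e^{O(\delta)n}$.
\end{proof}

\begin{proof}[Proof of statement (i) of Theorem~\ref{thm:main}]
Let $E$ have a basis consisting of $v_0$ and of symbols $v_{\zeta,\tau}$, where $\zeta\in\Q+i\Q$ and $\tau\in\Q\cap(0,1)$. Define $F_n$ by $v_0\mapsto Q_n$ and $v_{\zeta,\tau}\mapsto T_n^{\zeta,\tau}$. Then $|F_{n,v}(s)|\le C_v^n(1+|s|)^n$. As $E$ is countable, (A2) gives a subsequence along which $\frac1n\log|F_{n,v}|\Rightarrow u_v\in\mathcal S$ for every $v$. The triangle inequality gives \eqref{ultra}, and $u_{v_0}=U$. So $u$ is a lift, and $\Phi\le\Phi_u$ by Proposition~\ref{prop:upper}.

Let $\Phi(z,t)<c$, and take $R$ and rational $\zeta,\tau$ as in Proposition~\ref{prop:taylor}. Label the circle $|s-z|=R$ by $v_{\zeta,\tau}$, and the circle $|s-z|=1/R$ by $v_0-v_{\zeta,\tau}$. This network has period $v_0$ and shows that $\Phi_u(z,t)\le c$.
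\end{proof}

\section{Proof of statement (ii) of Theorem~\ref{thm:main} and of Corollary~\ref{cor:unique}}\label{sec:suf}

Up to and including Proposition~\ref{prop:extremal}, the space $E$ has finite dimension. We write $E^*$ for its dual over $\Q$, and $E_\C$, $E_\C^*$ for the complexifications. If $u_v(s)$ is finite for $v\ne0$, then $u(s)\colon v\mapsto u_v(s)$ is a \emph{gauge} on $E$. Gauges and their adapted bases are discussed in Appendix~\ref{app}.

\begin{prop}\label{prop:key}
Let $(u_v)_{v\in E}$ and $(w_\ell)_{\ell\in E^*}$ be ultrametric families of subharmonic functions in a disk $D$. Suppose that for some $K$ all the functions $u_v+K|s|^2$, $v\ne0$, are finite and convex. For $s\in D$ choose a basis $(v_i)$ adapted to $u(s)$, with dual basis $(v_i^*)$, and put
$$
h(s)=\max_i\bigl(u_{v_i}(s)+w_{v_i^*}(s)\bigr).
$$
Then $h$ is subharmonic.
\end{prop}

The difficulty is that the basis depends on $s$. In fact $h$ is a \emph{minimum} of subharmonic functions.

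\begin{proof}
Suppose first that the functions $w_\ell+K|s|^2$, $\ell\ne0$, are also finite and convex. To each representation $\pi$ of the identity tensor as a finite sum $\sum_a x_a\otimes y_a\in E\otimes E^*$ we attach the function $h_\pi=\max_a(u_{x_a}+w_{y_a})$. There are countably many $\pi$. Each $h_\pi$ is subharmonic, and $h_\pi+2K|s|^2$ is convex. By Proposition~\ref{prop:linalg}, $h=\min_\pi h_\pi$, and for any \emph{two} points of $D$ there is one $\pi$ with $h=h_\pi$ at both. Comparing $h$ with this $h_\pi$ on the segment between the two points, we see that $h+2K|s|^2$ is convex.

Hence $\Delta h$ is a measure with a nonnegative singular part. By Alexandrov's theorem \cite[\S6.4]{EG}, the functions $h$ and $h_\pi$ have second order expansions almost everywhere, and these give the absolutely continuous parts of their Laplacians. The expansions agree at almost every point of $\{h=h_\pi\}$, because almost every point of this set is a density point. These sets cover $D$, so $\Delta h\ge0$.

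For general $w$, shrink $D$ so that the $w_\ell$ have a common upper bound. For $\ell\ne0$ replace $w_\ell$ by
$$
\sup_{s'\in D}\bigl(\max(w_\ell(s'),-M)-M^2|s-s'|^2\bigr).
$$
These functions form an ultrametric family, become convex after adding $M^2|s|^2$, and decrease to $w_\ell$ as $M\to\infty$. Only points with $|s-s'|=O(M^{-1/2})$ matter in the supremum. So on any smaller disk, for large $M$, they are continuous suprema of translates of subharmonic functions, and thus subharmonic. The corresponding functions $h$ are subharmonic and decrease to the original one.
\end{proof}

We now turn gauges into ordinary norms. Fix a Hermitian norm $|\cdot|$ on $E_\C$. Let $E_c(s)$ be the complex span of $\{v\in E:u_v(s)\le c\}$, and define
$$
\|\xi\|_{n,s}=\sup_{c\in\R}e^{nc}\dist\bigl(\xi,E_c(s)\bigr),\qquad\xi\in E_\C .
$$
Let $\|\cdot\|^*_{n,s}$ be the dual norm on $E_\C^*$. Three properties follow directly from the definition.
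\begin{enumerate}[(N1)]
\item If $\eta\in\R$ and $u_v(s)\le u_v(s')+\eta$ for all $v$, then $\|\cdot\|_{n,s}\le e^{n\eta}\|\cdot\|_{n,s'}$. The same comparison holds between two different families.
\item For $v\in E$ we have $\|v\|_{n,s}\le|v|\,e^{nu_v(s)}$. If $\ell\in E^*_\C$ vanishes on $E_c(s)$, then $\|\ell\|^*_{n,s}\le|\ell|\,e^{-nc}$.
\item If $(v_i)$ is adapted to $u(s)$, then $\|\xi\|_{n,s}$ is comparable to $\max_i|v_i^*(\xi)|\,e^{nu_{v_i}(s)}$, with constants that depend only on the basis.
\end{enumerate}

\begin{prop}\label{prop:limit}
Let $u$ be as in Proposition~\ref{prop:key}, with the functions $u_v$, $v\ne0$, uniformly bounded and equicontinuous. Let $\xi_n\colon D\to E_\C$ be holomorphic, with $\int_D\|\xi_n\|_{n,s}\,dA\le Ce^{nc}$. Then, along a subsequence,
$$
\frac1n\log\|\xi_n(s)\|_{n,s}\Rightarrow h(s),
$$
where $h$ is subharmonic and $h\le c$.
\end{prop}

\begin{proof}
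The mean value property on small disks and (N1) give $\limsup\frac1n\log\|\xi_n(s_n)\|_{n,s_n}\le c$ whenever $s_n\to s\in D$. In particular, $\frac1n\log|\xi_n|$ is locally uniformly bounded above. By (A2) we may assume that $\frac1n\log|\ell(\xi_n)|\Rightarrow w_\ell$ for each of the countably many $\ell\in E^*$. The family $w$ is ultrametric. If $s_n\to s$ and $(v_i)$ is adapted to $u(s)$, then (N1) and (N3) give
$$
\frac1n\log\|\xi_n(s_n)\|_{n,s_n}=\max_i\Bigl(u_{v_i}(s)+\frac1n\log|v_i^*(\xi_n(s_n))|\Bigr)+o(1).
$$
So the limit is the function $h$ of Proposition~\ref{prop:key}.
\end{proof}

Put $\rho(s)=\frac12\log(1+|s|^2)$. We call an ultrametric family in $\mathcal S$ \emph{regular} if the functions $\varphi_v=u_v-\rho$, $v\ne0$, are uniformly bounded and equicontinuous on the sphere $\overline\C$, and if for some $K$ all the functions $\varphi_v(s)+K|s|^2$ and $\varphi_v(1/s)+K|s|^2$ are convex in $\D_2$.

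\begin{prop}\label{prop:dbar}
Let $u$ be regular, and let $R,\eps>0$. For all sufficiently large $n$ and every smooth $\psi\colon\C\to E^*_\C$ supported in $\D_R$, there is a smooth $g\colon\C\to E_\C^*$ such that $\dbar g=\psi$, $g(s)=O(|s|^{n-1})$ at infinity, and
$$
\sup_s\|g(s)\|^*_{n,s}\le e^{\eps n}\sup_s\|\psi(s)\|^*_{n,s}.
$$
\end{prop}

\begin{proof}
Replacing $u_v$ by $(1-\delta)u_v+\delta\rho$ changes the norms by a factor $e^{O(\delta)n}$. So we may assume that $u_v-\delta\rho\in(1-\delta)\mathcal S$ for all $v$, with some $\delta>0$.

\emph{Step 1: duality.} The function $g_0(s)=\frac1\pi\int\frac{\psi(z)}{s-z}\,dA(z)$ solves $\dbar g_0=\psi$. We must bound its distance to the $E_\C^*$-valued polynomials of degree less than $n$, in the Banach space of continuous $g$ with $\|g(s)\|^*_{n,s}\to0$ at infinity. By the Hahn--Banach and Riesz theorems, this distance equals $|\int\langle g_0,\phi\rangle\,d\nu|$. Here $\nu$ is a probability measure on $\C$, the function $\phi\colon\C\to E_\C$ satisfies $\|\phi(s)\|_{n,s}\le1$, and $\int s^j\phi\,d\nu=0$ for $0\le j<n$. Moreover,
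$$
\int\langle g_0,\phi\rangle\,d\nu=\int\langle\psi,\xi\rangle\,dA,\qquad
\xi(z)=\frac1\pi\int\frac{\phi(s)\,d\nu(s)}{s-z}=\frac1\pi\int\frac{s^n}{z^n}\,\frac{\phi(s)\,d\nu(s)}{s-z}.
$$
The last equality holds because $(s^n-z^n)/(s-z)$ has degree $n-1$ in $s$. Let $\omega$ be spherical area. Since $\eps$ is arbitrary, it is enough to show that $\int\|\xi(z)\|_{n,z}\,d\omega\le e^{\eps n}$ for large $n$ and all such $\xi$.

\emph{Step 2: local holomorphic approximation.} Suppose instead that $M_n=\int\|\xi_n\|_{n,z}\,d\omega>e^{\eps n}$ along a subsequence. Cover $\overline\C$ by finitely many small open disks $D$, each lying in one of the charts $|s|<2$ and $|1/s|<2$. Put $\theta_D(s)=1$ in the first case and $\theta_D(s)=s$ in the second. We take the disks so small that each function $u_v-\log|\theta_D|$, $v\ne0$, oscillates by at most $\eps/2$ on $D$. Define
$$
\xi_n^D(z)=\frac1{\pi M_n}\int_{\C\setminus D}\frac{\theta_D(s)^n}{\theta_D(z)^n}\,\frac{\phi_n(s)\,d\nu_n(s)}{s-z}.
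$$
Then $\theta_D^n\xi_n^D$ is holomorphic in $D$, also at $\infty$ if $\infty\in D$. The difference $\xi_n/M_n-\xi^D_n$ is the same integral taken over $D$. By (N1), and since $\sup_s\int|s-z|^{-1}d\omega(z)<\infty$,
\begin{equation}\label{localerror}
\int_D\bigl\|\xi_n/M_n-\xi_n^D\bigr\|_{n,z}\,d\omega\le Ce^{-\eps n/2}.
\end{equation}

\emph{Step 3: the maximum principle.} Apply Proposition~\ref{prop:limit} in the local coordinate of $D$, to the functions $\theta_D^n\xi_n^D$ and the family $u_v-\log|\theta_D|$. Along a subsequence,
$$
\frac1n\log\|\xi_n^D(z)\|_{n,z}\Rightarrow h_D(z)\le0
$$
for every $D$. Subtracting the same continuous function from all members of a family subtracts it from the limit. So the same proposition shows that $h_D-\delta(\rho-\log|\theta_D|)$ is subharmonic. As $\rho-\log|\theta_D|$ is smooth and strictly subharmonic, $h_D$ has no finite local maximum.

On $D\cap D'$, estimate \eqref{localerror} and Proposition~\ref{prop:limit} bound the norm of $\xi^D_n-\xi_n^{D'}$ by $e^{-\eps n/2+o(n)}$, locally uniformly. Hence the functions $\max(h_D,-\eps/2)$ agree on overlaps. They define an upper semicontinuous function on $\overline\C$, which attains its maximum. By the previous paragraph this maximum is $-\eps/2$. Now choose compact subsets of the disks $D$ that still cover $\overline\C$. On each of them $\|\xi^D_n\|_{n,z}\to0$ uniformly. With \eqref{localerror} this gives $\int\|\xi_n/M_n\|_{n,z}\,d\omega\to0$, whereas this integral equals $1$.
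\end{proof}

An $E^*_\C$-valued polynomial $F$ is the same thing as a $\Q$-linear map $v\mapsto F_v$ into the scalar polynomials. For regular $u$ let
$$
\mathcal B_n(u)=\Bigl\{F:\ \deg F\le n,\ \sup_s\|F(s)\|^*_{n,s}\le1\Bigr\}.
$$
By (N2),
\begin{equation}\label{ball}
|F_v(s)|\le|v|\,e^{nu_v(s)}\qquad\text{for }F\in\mathcal B_n(u).
\end{equation}
The next result shows that both \eqref{ball} and Proposition~\ref{prop:upper} are sharp. We use definition \eqref{Phiu} for any family with a marked vector $v_0\ne0$.

\begin{prop}\label{prop:extremal}
Let $u$ be regular and $v_0\ne0$.
\begin{enumerate}[(a)]
\item Let $\eps>0$. For all large $n$ and every $z\in\C$ there is $F\in\mathcal B_n(u)$ with $|F_{v_0}(z)|\ge e^{n(u_{v_0}(z)-\eps)}$.
\item Let $z\in\C$, $0<t<1$ and $c<\Phi_u(z,t)$. For all large $n$ there is $F\in\mathcal B_n(u)$ with $|F_{v_0}^{[k]}(z)|\ge e^{nc}$, where $k=\lceil tn\rceil$.
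\end{enumerate}
\end{prop}

\begin{proof}
In both parts it suffices to estimate $\|F\|^*_{n,s}$ on a large fixed disk $\overline{\D_R}$, at the cost of a factor $e^{\eps n}$. This follows from the maximum principle for $s^{-n}F$ and from (N1), since the functions $u_v-\log|s|$ oscillate by at most $\eps/2$ on $|s|\ge R$ when $R$ is large.

(a) The substitution $F(s)\mapsto s^nF(1/s)$, $u_v(s)\mapsto u_v(1/s)+\log|s|$ preserves the setting. By compactness it is therefore enough to treat $z$ in a neighborhood of a given point $z_0$ with $|z_0|\le1$. Put $c=u_{v_0}(z_0)-2\eps$. Choose $\ell\in E^*$ that vanishes on $E_{c+\eps}(z_0)$ and has $\ell(v_0)=1$. For $s$ in a small disk about $z_0$, it vanishes on $E_c(s)$, so that $\|\ell\|^*_{n,s}\le|\ell|e^{-nc}$.

Let $\chi$ be a smooth cutoff supported in this disk and equal to $1$ near $z_0$. For $z$ close to $z_0$, solve $\dbar g=\ell\,\dbar\chi/(s-z)$ by Proposition~\ref{prop:dbar}. Then $F=\chi\ell-(s-z)g$ is a polynomial of degree at most $n$, with $F_{v_0}(z)=1$ and $\sup_s\|F\|^*_{n,s}\le Ce^{n(2\eps-c)}$. Normalizing $F$ proves (a), since $\eps$ is arbitrary.

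(b) Choose $\eps>0$ so that $c_1=c+4\eps$ satisfies $c_1+2\eps<\Phi_u(z,t)$, and write $L(s)=t\log|s-z|$. Call a path $\gamma\subset\C\setminus\{z\}$ with label $v$ \emph{low} if $u_v-L<c_1+2\eps$ on $\gamma$. The periods of the networks made of low paths form a subspace of $E$. By \eqref{Phiu}, this subspace does not contain $v_0$. Let $\ell\in E^*$ vanish on it, with $\ell(v_0)=1$.

For a finite collection of low labeled paths, consider the number
$$
-\sum_j\ell(v_j)\int_{\gamma_j}\frac{ds}{s-z}.
$$
It vanishes when Kirchhoff's law holds. So it is a $\Q$-linear function of the boundary $\sum_j\partial\gamma_j\otimes v_j$. Extend it linearly to all finite $E$-valued combinations of points. This gives a function $f_0\colon\C\setminus\{z\}\to E^*_\C$, with no regularity, such that for every $v$
\begin{equation}\label{primitive}
\langle f_0(s),v\rangle+\ell(v)\log(s-z)\ \text{ is locally constant on }\{u_v-L<c_1+2\eps\}.
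\end{equation}

We smooth $f_0$ as follows. Since $0<t<1$ and $u_v\ge\rho-C$, the sets in \eqref{primitive} with $v\ne0$ lie in one compact annulus about $z$. Cover it by finitely many disks $D_j\not\ni z$, with centers $s_j$, on which each $u_v-L$ oscillates by less than $\eps$. Take $\chi_j\in C_c^\infty(D_j)$ with sum $1$ on the annulus, and put
$$
f(s)=\sum_j\chi_j(s)\Bigl(f_0(s_j)-\ell\,\log\frac{s-z}{s_j-z}\Bigr),
$$
with the branch of the logarithm that vanishes at $s_j$. If $s\in D_j$ and $u_v(s)-L(s)<c_1+\eps$, then $D_j$ lies in the set \eqref{primitive}, and the $j$th bracket takes the value $\langle f_0(s),v\rangle$ at $v$. Thus $\langle f,v\rangle=\langle f_0,v\rangle$ on the open set $\{u_v-L<c_1+\eps\}$. It follows that at every $s\ne z$
\begin{equation}\label{vanish}
\dbar f,\quad\nabla\dbar f\quad\text{and}\quad\ell+(s-z)\partial f\quad\text{vanish on }E_{c_1+L(s)}(s).
\end{equation}
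The function $f$ is smooth, does not depend on $n$, and has compact support in $\C\setminus\{z\}$.

Put $\psi=(s-z)^k\dbar f$. By \eqref{vanish} and (N2), the norms of $\psi$ and $\nabla\psi$ are at most $Cne^{-nc_1}$. Solve $\dbar g=\psi$ by Proposition~\ref{prop:dbar}. Then $G=(s-z)^kf-g$ is a polynomial of degree less than $n$. Define
\begin{align*}
F&=\ell\,(s-z)^k+(s-z)G'-kG\\
&=(s-z)^k\bigl(\ell+(s-z)\partial f\bigr)-(s-z)\partial g+kg .
\end{align*}
The first line shows that $F$ is a polynomial of degree at most $n$ with $F^{[k]}(z)=\ell$, so that $F^{[k]}_{v_0}(z)=1$.

We estimate $F$ on $\overline{\D_R}$ by the second line. Its first term has norm at most $Ce^{-nc_1}$, by \eqref{vanish} and (N2). For the second term we use the interior estimate
$$
\|\partial g(s)\|\le C_r\sup_{|s'-s|\le r}\bigl(\|g(s')\|+\|\nabla\dbar g(s')\|\bigr),
$$
which follows from the Cauchy--Pompeiu formula and holds in any fixed norm. For small $r$, (N1) lets us freeze the norm at the cost of a factor $e^{\eps n}$. Altogether, $\sup_\C\|F\|^*_{n,s}\le Cn^2e^{n(3\eps-c_1)}$, which is less than $e^{-nc}$ for large $n$. The polynomial $e^{nc}F$ has the required properties.
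\end{proof}

To keep the zeros bounded we use the corona theorem with a bound independent of the number of functions \cite{Ro}: \emph{if $\phi_1,\dots,\phi_N$ are holomorphic in a disk and $\delta^2\le\sum|\phi_l|^2\le1$, then there are holomorphic $g_l$ with $\sum g_l\phi_l=1$ and $|g_l|\le C\delta^{-4}$, where $C$ is an absolute constant.}

\begin{proof}[Proof of statement (ii) of Theorem~\ref{thm:main}]
Write $E$ as an increasing union of finite-dimensional spaces $E^j\ni v_0$, with Hermitian norms induced from one norm on $E_\C$. Proposition~\ref{prop:regular} gives regular families $u^j$ on $E^j$ such that $u^j_v\downarrow u_v$ for every $v$. By \eqref{Phiu}, $\Phi_{u^j}\ge\Phi_u$. Let $\{y_i\}$ and $\{(z_i,t_i)\}$ be test sets for $U$ and $\Phi_u$.

Let $j=j(m)\to\infty$ so slowly that $j\dim E^j=e^{o(m)}$ and that the conclusions of Proposition~\ref{prop:extremal} hold for $\mathcal B_m=\mathcal B_m(u^j)$ in the following cases: (a) with $\eps=1/j$, and (b) at $(z_i,t_i)$ with $c=\Phi_u(z_i,t_i)-1/j$, for all $i\le j$ for which this number is finite.

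The set $\mathcal B_m$ is the unit ball of a normed space of dimension $N=e^{o(m)}$. Choose a basis $F^1,\dots,F^N\in\mathcal B_m$ whose determinant has maximal modulus. By Cramer's rule, each element of $\mathcal B_m$ is a combination of the $F^l$ with coefficients of modulus at most $1$.

\emph{Step 1: confining the zeros.} Let $\supp\mu_0\subset\D_r$. The function
$$
\Theta(s)=s\exp\int\log(1-y/s)\,d\mu_0(y)
$$
is holomorphic and has no zeros on $|s|\ge r$, where $|\Theta|=e^U$. By Dini's theorem on the sphere, $u^j_{v_0}-U\to0$ uniformly on $|s|\ge r$. The functions $\phi_l=F^l_{v_0}/\Theta^m$ are holomorphic in the variable $r/s\in\D_1$. By \eqref{ball} and (a),
$$
e^{-o(m)}\le\sum_l|\phi_l|^2\le e^{o(m)} .
$$
The corona theorem gives holomorphic $g_l$ with $\sum g_l\phi_l=1$ and $|g_l|\le e^{o(m)}$. Let $g_{l,d}$ be the Taylor polynomial of $g_l$ of order $d$ in $r/s$. For numbers $|c_l|\le1$ put
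$$
F=\sum_l\bigl((s/r)^dg_{l,d}+c_l\bigr)F^l .
$$
This is a polynomial. Uniformly in $d$, in the $c_l$, and in $|s|\ge2r$,
\begin{equation}\label{outside}
F_{v_0}(s)=(s/r)^d\,\Theta(s)^m\bigl(1+O(2^{-d}e^{o(m)})\bigr).
\end{equation}
Given $n$, we take $m=n-d$, where $d/n\to0$ so slowly that the error in \eqref{outside} tends to zero. For large $n$, the polynomial $F_{v_0}$ then has degree exactly $n$, its leading coefficient has modulus $e^{o(n)}$, and its zeros lie in $\D_{2r}$. Let $Q_n$ be its monic multiple. The finitely many remaining $Q_n$ are arbitrary.

The factors in front of the $F^l$ are polynomials bounded by $e^{o(n)}$ on compact sets. Since the $u^j_v$ are continuous and decrease to $u_v$, inequality \eqref{ball} shows that $F=F_n$ satisfies \eqref{dominated}.

\emph{Step 2: choosing the $c_l$.} Consider the $2j$ linear functionals
$$
F\mapsto F_{v_0}(y_i),\qquad F\mapsto F_{v_0}^{[\lceil t_im\rceil]}(z_i),\qquad i\le j .
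$$
For each such functional $\Lambda$ there is an $l$ with $|\Lambda(F^l)|\ge N^{-1}\sup_{\mathcal B_m}|\Lambda|$. Let the $c_l$ be independent and uniformly distributed in $\D_1$. Conditioning on all but this one, we see that $|\Lambda(F)|<|\Lambda(F^l)|/(2j)$ has probability at most $(2j)^{-2}$. Hence some choice of the $c_l$ gives $|\Lambda(F)|\ge e^{-o(n)}\sup_{\mathcal B_m}|\Lambda|$ for all $2j$ functionals. We fix this choice.

Every subsequential limit of $\frac1n\log|Q_n|$ is at most $U$ by \eqref{dominated}, and it is at least $U$ at the points $y_i$. By (A3) it equals $U$. So $\{Q_n\}$ is admissible. Likewise, every profile of a subsequence is at most $\Phi_u$ by Proposition~\ref{prop:upper}, and it is at least $\Phi_u$ at the points $(z_i,t_i)$. So it equals $\Phi_u$. By (A1), $\Phi_n\Rightarrow\Phi_u$ along the whole sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
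A closed curve with winding number $q\ne0$, labeled by $v_0/q$, is a network with period $v_0$. So $\Phi_u\le W_U$ for every lift. If $E=\Q v_0$, the paths with nonzero labels in any network of period $v_0$ contain such a curve, and $\Phi_u=W_U$. Thus $W_U$ is the largest profile.

Given a splitting, let $E=\Q^2$ and $v_0=(1,1)$. Assign $\alpha$, $\beta$, $U$ to the lines through $(1,0)$, $(0,1)$, $(1,1)$, and assign $\max(\alpha,\beta)$ to all other lines. At each point at most one line has a value below the maximum, so this is a lift. Closed curves labeled by $(1,0)$ and $(0,1)$ show that its profile is at most $\max(W_\alpha,W_\beta)$. Conversely, let $\Phi(z,t)<c$. In the proof of statement (i), the functions $\alpha=u_{v_{\zeta,\tau}}$ and $\beta=u_{v_0-v_{\zeta,\tau}}$ form a splitting with $W_\alpha(z,t)\le c$ and $W_\beta(z,t)\le c$. This proves \eqref{lower}. The uniqueness criterion follows from it and from Proposition~\ref{prop:profile}.

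Finally, let $u,u'$ be lifts and $a\ge0$. The functions $\max(u_v,u'_{v'}-a)$ form a lift on $E\oplus E'$, with marked vector $(v_0,v_0')$. By projecting networks and by taking their unions, we find that its profile is $\max(\Phi_u,\Phi_{u'}-a)$. So if $\Phi\ne W_U$ is a profile, the functions $\max(\Phi,W_U-a)$ include a continuum of distinct profiles.
\end{proof}

\section{Proof of Theorems~\ref{thm:radial} and \ref{thm:arc}}\label{sec:explicit}

We first show that all profiles agree at a point governed by a smooth saddle. The condition $\nabla\phi(s_*)=0$ below means that $z=s_*-t/\mathcal C(s_*,0)$, which is the equation of a characteristic of \eqref{hopf}.

\begin{prop}\label{prop:rigid}
Let $\gamma$ be a circle enclosing $z$, and let $\phi(s)=U(s)-t\log|s-z|$. Suppose that the maximum of $\phi$ on $\gamma$ is attained at a point $s_*$ where $\phi$ is differentiable and $\nabla\phi(s_*)=0$. Then $\Phi(z,t)=\phi(s_*)$ for every profile $\Phi$.
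\end{prop}

\begin{proof}
Let $c=\phi(s_*)$. We know that $\Phi(z,t)\le c$; suppose that the inequality is strict. With $k=\lfloor tn\rfloor$, put
$$
A_n=\frac{T_n^{z,t}}{(s-z)^k},\qquad B_n=\frac{Q_n-T_n^{z,t}}{(s-z)^k}.
$$
Along a subsequence, $\frac1n\log|A_n|\Rightarrow a$ and $\frac1n\log|B_n|\Rightarrow b$, where $a$ is subharmonic on $\overline\C\setminus\{z\}$ and $b$ is subharmonic on $\C$. Each of $a,b,\phi$ is at most the maximum of the other two.

The Cauchy integral of $A_n+B_n$ over $\gamma$ equals $Q_n^{[k]}(z)+B_n$ inside $\gamma$, and it equals $Q_n^{[k]}(z)-A_n$ outside. So $b\le c$ inside and $a\le c$ outside. By Proposition~\ref{prop:taylor}, neither inequality is an identity. A positive superharmonic function in a disk is bounded below by a multiple of the distance to the boundary. Hence there is $\kappa>0$ such that, near $s_*$,
$$
b\le c-\kappa\dist(s,\gamma)\ \text{ inside }\gamma,\qquad a\le c-\kappa\dist(s,\gamma)\ \text{ outside }\gamma .
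$$
Outside $\gamma$ we also have $b\le\max(a,\phi)\le c+o(|s-s_*|)$. Averaging $b$ over a small disk about $s_*$ gives $b(s_*)<c$. In the same way $a(s_*)<c$. This contradicts $\phi\le\max(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
The right derivative of $U(r)-t\log(r-|z|)$ has the sign of $m(r)-tr/(r-|z|)$, which increases strictly with $r$. Let $r=|s_*|>0$ be a continuity point of $m$ with $m(r)>t$, and put $z=s_*(1-t/m(r))\in\Gamma_t$. Then $r$ is the minimizer in the definition of $w_t(z)$. The function $\phi=U-t\log|\cdot-z|$ is differentiable at $s_*$, with $\nabla\phi(s_*)=0$, and
\begin{equation}\label{strictmax}
\phi(s)<\phi(s_*)=w_t(z)\qquad\text{for }|s|=r,\ s\ne s_* .
\end{equation}

\emph{Necessity.} Pass to a subsequence with a profile $\Phi$. Circles centered at the origin show that $\Phi(\cdot,t)\le w_t$. By Proposition~\ref{prop:rigid},
$$
\Phi\bigl(s_*(1-t'/m(r)),t'\bigr)=U(r)-t'\log\bigl(t'r/m(r)\bigr),\qquad 0<t'<m(r).
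$$
The right-hand side is continuous in $t'$, so \eqref{sandwich} gives \eqref{radial}.

\emph{Sufficiency.} Write $k=k_n$ and $V=H(t)+U^\nu$. Choose monic polynomials $G_n$ of degree $n-k$, with uniformly bounded zeros, such that $\frac1n\log|G_n|\to U^\nu$ in $L^1_{\rm loc}$. Put
$$
P_n(s)=k\binom nk\int_0^s(s-z)^{k-1}G_n(z)\,dz .
$$
Then $P_n$ is monic of degree $n$, and $P_n^{[k]}=\binom nkG_n$. On the segment $[0,s]$, condition \eqref{radial} gives $V(z)+t\log|s-z|\le U(s)$. Hence $\limsup\frac1n\log|P_n|\le U$ off the origin.

To bound the zeros of $P_n$ we use Szeg\H o's composition theorem \cite[\S3.4]{RS}. It states that if $\sum\binom Nja_js^j$ and $\sum\binom Njb_js^j$ have degree $N$ and have their zeros in $\overline{\D_{r_1}}$ and $\overline{\D_{r_2}}$, then $\sum\binom Nja_jb_js^j$ has its zeros in $\overline{\D_{r_1r_2}}$. With $N=n-k$, the polynomial $s^{-k}P_n$ is the composition of $G_n$ and
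$$
\sum_{j=0}^{N}\binom n{j+k}s^j=s^{-k}\Bigl((1+s)^n-\sum_{i<k}\binom nis^i\Bigr).
$$
The latter has no zeros with $|s|^{1-k/n}>4$, because there $|1+s|^n\ge(|s|/2)^n>2^n|s|^k$. So the zeros of $P_n$ are uniformly bounded.

It remains to choose the constants of integration. Let $r_t=\inf\{r:m(r)>t\}$. If $r_t=0$, put $Q_n=P_n$. Otherwise let $\mu'\le\mu_0$ be the rotationally invariant measure of mass $t$ on $\overline{\D_{r_t}}$ that agrees with $\mu_0$ on $\D_{r_t}$. The potential $U^{\mu_0-\mu'}$ equals a constant $\kappa$ on $\D_{r_t}$ and is at least $\kappa$ elsewhere. Take polynomials $R_n$ of degree $k-1$, with leading coefficient $e^{n\kappa}$ and uniformly bounded zeros, such that $\frac1n\log|R_n|\to U^{\mu'}+\kappa$. This limit is at most $U$, with equality on $\D_{r_t}$. By Fubini's theorem there is $c_n\in\D_1$ such that $Q_n=P_n+c_nR_n$ satisfies $|Q_n|\ge|R_n|/n$ on $\D_{r_t}$, outside a set of area $O(n^{-2})$. The zeros of $Q_n$ are uniformly bounded, since $|R_n|<|P_n|$ outside a large fixed disk. Also $Q_n^{(k)}=P_n^{(k)}$, so $\sigma_{n,k}\to\nu$.

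Let $\widetilde U$ be a subsequential limit of $\frac1n\log|Q_n|$. Then $\widetilde U\le U$, with equality on $\D_{r_t}$. Let $|s_*|>r_t$ be a continuity point of $m$. If $\widetilde U(s_*)<U(s_*)$, then by \eqref{strictmax} the maximum of $\widetilde U-t\log|\cdot-z|$ on the circle $|s|=|s_*|$ is less than $w_t(z)$. Cauchy's formula would then give $V(z)<w_t(z)$, contrary to \eqref{radial}. So $\widetilde U=U$ almost everywhere, and $\{Q_n\}$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
Put $p=\lambda p_++(1-\lambda)p_-$. By \eqref{entropy}, $p\ne0$ and $p_+\ne p_-$. Since $\inf_{r>0}(r|q|-\log r)=1+\log|q|$, we can choose $r_\pm>0$ such that the numbers $b_\pm=r_\pm|p_\pm|-\log r_\pm$ satisfy
$$
b:=\lambda b_++(1-\lambda)b_-<1+\log|p| .
$$
Choose $\zeta\in\C$ with $\Re(p_+\zeta)+b_+=\Re(p_-\zeta)+b_-$. The common value is $\Re(p\zeta)+b$. Put
$$
z_t=s_0+t\zeta,\qquad c_t=U(s_0)+t\Re(p\zeta)-t\log t .
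$$

Let $D$ be a small disk about $s_0$ with $\mu_0(\partial D)=0$ and $\mu_0(D)<1$. Near $\overline D$ we have $\frac1n\log|e^{nf_+}+e^{nf_-}|\to U$ in $L^1_{\rm loc}$. So there is an admissible sequence whose zeros in $D$ are exactly those of $e^{nf_+}+e^{nf_-}$. In $D$,
$$
Q_n=e^{nf_++h_n}+e^{nf_-+h_n},
$$
with $h_n$ holomorphic. The harmonic functions $\frac1n\Re h_n$ tend to $0$ in $L^1_{\rm loc}(D)$, hence locally uniformly. Apply Cauchy's inequality to the two terms separately, on the circles $|s-z_t|=tr_\pm$. Any profile $\Phi$ of this sequence then satisfies
\begin{equation}\label{crystal}
\Phi(z_t,t)\le c_t+tb+O(t^2),\qquad t\to0 .
\end{equation}

Next we bound $W_U(z_t,t)$ from below. Fix $0<q<|p|$ with $1+\log q>b$. Near $s_0$ we have $U\ge\Re(\lambda f_++(1-\lambda)f_-)$. So there is $y_0>0$ such that, for small $t$,
$$
U(s)\ge U(s_0)+t\Re(p\zeta)+qy-O(t^2)\qquad\text{for }s=z_t+y\,\bar p/|p|,\quad0<y\le y_0 .
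$$
Minimizing $qy-t\log y$, we get on this segment
\begin{equation}\label{ray}
U(s)-t\log|s-z_t|\ge c_t+t(1+\log q)-O(t^2).
\end{equation}

A closed curve that winds about $z_t$ either meets the segment or winds about its far end. In the second case the maximum principle gives a point $s$ on the curve with $U(s)\ge U(s_0)+qy_0/2$. At such points $\log|s-z_t|\le U(s)+C$. So for small $t$ the left-hand side of \eqref{ray} exceeds $U(s_0)+qy_0/4$ there, and \eqref{ray} holds again.

Therefore $W_U(z_t,t)\ge c_t+t(1+\log q)-O(t^2)$. By \eqref{crystal}, $\Phi(\cdot,t)\ne W_U(\cdot,t)$ for all small $t$. By Theorem~\ref{thm:main}, both $\Phi$ and $W_U$ are profiles of admissible sequences defined for all $n$.
\end{proof}

\section{Some examples}\label{sec:examples}

We begin with the uniform distribution on the unit circle, which is the example used in \cite{MFR} to illustrate the difficulty with complex zeros. Here $U=\max(0,\log|s|)$. The splitting $\alpha=0$, $\beta=\log|s|$ has $W_\alpha\equiv-\infty$. It gives the flow $\mu_t=(1-t)\delta_0$, which is that of $z^n-1$. On the other hand,
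$$
w_t(z)=\begin{cases}-t\log(1-|z|),&|z|\le1-t,\\ H(t)+(1-t)\log|z|,&|z|>1-t,\end{cases}
\qquad\Gamma_t=\{|z|>1-t\}.
$$
By Theorem~\ref{thm:radial}, the possible limits at time $t$ are the Riesz measures of all subharmonic minorants of $w_t$ that agree with it for $|z|>1-t$. For example, the uniform measure of mass $1-t$ on the circle $|z|=r$ is a limit if and only if
$$
r\le(1-t)\,t^{t/(1-t)} .
$$
Since $\Delta w_t>0$ for $0<|z|<1-t$, we may also subtract from $w_t$ a small multiple of any nonnegative test function supported there. So a limit need not be rotationally invariant.

\medskip

Next consider equilibrium measures of analytic arcs. The potential is constant on the arc, so $p_+=-\kappa p_-$, where $\kappa\ge1$ is the ratio of the two normal derivatives of the Green function. Condition \eqref{entropy} becomes $|\lambda(\kappa+1)-1|>\kappa^\lambda$. Differentiation at $\lambda=1$ shows that it holds if
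$$
\kappa\log\kappa>\kappa+1,\qquad\text{that is,}\qquad\kappa>3.591\ldots
$$
It never holds when $|p_+|=|p_-|$. This covers real measures, as well as equilibrium measures of arcs with the $S$-property $\kappa=1$.

The equilibrium measure of the half-circle $\{e^{i\theta}:|\theta|\le\pi/2\}$ has the Cauchy transform
$$
\frac1{2s}\Bigl(1+\frac{s+1}{\sqrt{s^2+1}}\Bigr),
$$
with the cut along the half-circle. At $s_0=1$ we get $p_\pm=(1\pm\sqrt2)/2$, so $\kappa=3+2\sqrt2$. By Theorem~\ref{thm:arc} and Corollary~\ref{cor:unique}, this measure has a continuum of flows, although its support does not separate the plane.

The half-circle also shows that lifts must allow cancellation. Suppose that $U=\max(\alpha_1,\dots,\alpha_d)$ with $\alpha_i\in\mathcal S$. Each $U-\alpha_i$ is nonnegative and superharmonic on the complement of the arc, which is connected, and one of them vanishes somewhere. So some $\alpha_i$ equals $U$, and the direct sum of the $\alpha_i$ gives only the profile $W_U$. None of the other flows comes from writing $U$ as a finite maximum on the whole plane.

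\appendix

\section{Auxiliary results}\label{app}

We use the following standard facts.
\begin{enumerate}[({A}1)]
\item The relation $f_n\Rightarrow f$ is $\Gamma$-convergence of $-f_n$ to $-f$. On a separable metric space, every sequence of extended real functions has a convergent subsequence, and limits are upper semicontinuous. A sequence converges if all its convergent subsequences have the same limit. See \cite[Chapters 6 and 8]{DM}.
\item A sequence of subharmonic functions on a domain that is locally uniformly bounded above has a subsequence that either converges in $L^1_{\rm loc}$ to a subharmonic $f$, or converges locally uniformly to $f=-\infty$. In both cases $f_n\Rightarrow f$ along it. The upper bound is Hartogs' lemma \cite[\S3.2]{Ho}, and the lower bound follows by taking means over small disks.
\item A \emph{test set} for a function $f$ is a countable set $T$ such that $\{(x,f(x)):x\in T\}$ is dense in the graph of $f$. On a separable metric space one always exists. If $g$ is upper semicontinuous and $g\ge f$ on $T$, then $g\ge f$ everywhere.
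\end{enumerate}

A \emph{gauge} on a finite-dimensional $\Q$-space $E$ is a function $a\colon E\to[-\infty,\infty)$ that is finite off $0$ and satisfies \eqref{ultra}. Its sublevel sets form a flag of subspaces. A basis $(v_i)$ is \emph{adapted} to $a$ if each of these subspaces is spanned by part of the basis. Equivalently,
$$
a\Bigl(\sum q_iv_i\Bigr)=\max\{a(v_i):q_i\ne0\}.
$$
Any two gauges have a common adapted basis. This is the Bruhat decomposition for pairs of flags; compare \cite{GI}.

\begin{prop}\label{prop:linalg}
Let $a$ and $b$ be gauges on $E$ and $E^*$. For a representation $\pi$ of the identity tensor as $\sum_kx_k\otimes y_k$, put $h_\pi(a,b)=\max_k(a(x_k)+b(y_k))$. If $(v_i)$ is adapted to $a$, then
$$
\min_\pi h_\pi(a,b)=\max_i\bigl(a(v_i)+b(v_i^*)\bigr).
$$
For any two pairs of gauges, $(a,b)$ and $(a',b')$, there is one $\pi$ that is minimal for both.
\end{prop}

\begin{proof}
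Let $(\ell_j)$ be adapted to $b$, and write $v_i^*=\sum_jq_{ij}\ell_j$. The identity tensor is $\sum_{i,j}q_{ij}v_i\otimes\ell_j$. For this representation $\pi_0$,
$$
h_{\pi_0}(a,b)=\max\{a(v_i)+b(\ell_j):q_{ij}\ne0\}=\max_i\bigl(a(v_i)+b(v_i^*)\bigr).
$$
If $q_{ij}\ne0$, then every representation has a term $x_k\otimes y_k$ in which $x_k$ has a nonzero $v_i$-coordinate and $y_k$ has a nonzero $\ell_j$-coordinate. For this term $a(x_k)+b(y_k)\ge a(v_i)+b(\ell_j)$. So $\pi_0$ is minimal. For the last assertion, take $(v_i)$ adapted to both $a$ and $a'$, and $(\ell_j)$ adapted to both $b$ and $b'$.
\end{proof}

Ordinary convolution destroys \eqref{ultra}. The sup-convolution, familiar from the theory of viscosity solutions, preserves it.

\begin{prop}\label{prop:regular}
Let $u$ be an ultrametric family in $\mathcal S$. There are ultrametric families $u^j$, regular on every finite-dimensional subspace of $E$, such that $u_v^j-\rho\downarrow u_v-\rho$ on $\overline\C$ for every $v$.
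\end{prop}

\begin{proof}
Identify $\overline\C$ with the unit sphere in $\R^3$, and extend $u_v-\rho$ to $\infty$ by its upper limit. For $v\ne0$ put $\psi_v=\max(u_v-\rho,-j)$ and
$$
\varphi_v^j(x)=\max_{y\in\overline\C}\bigl(\psi_v(y)-j|x-y|^2\bigr)=\max_{O\in SO(3)}\bigl(\psi_v(Ox)-j\|O-I\|^2\bigr).
$$
The two maxima agree because $|Ox-x|\le\|O-I\|$, with equality when the axis of $O$ is orthogonal to $x$. Let $u^j_v=\rho+\varphi^j_v$ for $v\ne0$, and $u^j_0\equiv-\infty$.

The first formula shows that $u^j$ satisfies \eqref{ultra}. By upper semicontinuity, it also shows that $\varphi^j_v\downarrow u_v-\rho$. On a finite-dimensional subspace the $\psi_v$ are uniformly bounded, as one sees by expanding $v$ in a basis. There each $\varphi_v^j$ is a maximum of functions of $x$ with uniformly bounded $C^2$ norms. This gives the required boundedness, equicontinuity and convexity.

Finally, $\Delta\rho\,dA$ is a multiple of spherical area, so the class $\{\psi:\psi+\rho\in\mathcal S\}$ is invariant under rotations. By the second formula, $u_v^j$ is a continuous supremum of subharmonic functions. Hence it belongs to $\mathcal S$.
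\end{proof}

\end{document}
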